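# On the Mumford–Tate conjecture for abelian varieties with a supercuspidal place

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be an abelian variety over a number field. We prove the Mumford–Tate conjecture for $J$ if the local Galois representation at one place is supercuspidal, for instance if it has no nonzero invariant isotropic subspace. Nothing is assumed about the dimension of $J$, its endomorphisms or the type of its $l$-adic Lie algebra. We also prove that a Tate class on a power of $J$ which is algebraic on one supersingular reduction is fixed by the Mumford–Tate group.

## Introduction

**0.1.** Let $J$ be a polarized abelian variety over a number field $k\subset\mathbb C$. For a prime $l$ put $V_l=T_l(J)\otimes\mathbb Q_l$, and let $G_l$ be the identity component of the Zariski closure of the image of $\mathrm{Gal}(\bar k/k)$ in $\mathrm{GL}(V_l)$. We write $\mathrm{MT}$ for the Mumford–Tate group of $J$, $E$ for $\mathrm{End}^0(J\otimes\bar k)$, and $\dagger$ for the involution defined by the polarization.

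**0.2. Mumford–Tate conjecture.** *For every $l$ one has $G_l=\mathrm{MT}\otimes\mathbb Q_l$.*

**0.3.** We shall use the following general results.

1) $G_l\subset \mathrm{MT}\otimes\mathbb Q_l$ (Deligne [2]).

2) $G_l$ is reductive, with commutant $E\otimes\mathbb Q_l$ (Faltings [3]).

3) The two groups have the same connected centre (Vasiu [20, Theorem 1.3.1]).

4) If the conjecture holds for one $l$, it holds for all $l$ (Larsen and Pink [7, Theorem 4.3]).

**0.4.** Tankeev [18] showed that the simple factors of $G_l$ are classical and act with minuscule weights, provided that $E$ has centre $\mathbb Q$ and splits at $l$. Pink [14] removed these hypotheses and deduced the conjecture when $E=\mathbb Q$ and $\dim J$ avoids the sequence $4,10,16,32,\dots$. Further cases follow from the presence of a suitable place of bad reduction (Hall [6], Gajda and Hindry [4]).

These proofs show that no proper subgroup of $\mathrm{MT}$ has all the known properties of $G_l$. They stop at tensor products, exterior powers and spin representations, which do occur for some abelian varieties. The first example is Mumford's group in dimension 4, studied by Noot [11].

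**0.5. Definition.** A finite place $v\nmid l$ of $k$ is *supercuspidal* for $J$ if $J$ has potentially good reduction at $v$, and every $a\in\mathrm{End}(V_l)$ which satisfies $a^\dagger=-a$ and commutes with $E$ and with a decomposition group at $v$ belongs to $E\otimes\mathbb Q_l$.

It is enough that the decomposition group leave no nonzero isotropic subspace of $V_l\otimes\overline{\mathbb Q}_l$ invariant. Indeed, the image of the monodromy operator is invariant and isotropic. If $a\ne0$, the same is true of an eigenspace of $a$ with nonzero eigenvalue or, when $a$ is nilpotent, of the image of its last nonzero power.

Our main result is the following.

**0.6. Theorem.** *If $J$ has a supercuspidal place, then the Mumford–Tate conjecture holds for $J$ and for all $l$.*

In particular, the Hodge and Tate conjectures are equivalent for all powers of such a variety.

**0.7. Corollary.** *Let $a,b\geq2$ be coprime. Let $f\in k[x]$ be a monic polynomial of degree $b$ which is an Eisenstein polynomial at a place $v\nmid ab$. Suppose that some power of the cardinality $q$ of the residue field is congruent to $-1$ modulo $ab$. Then the Mumford–Tate conjecture holds for the Jacobian of the curve $y^a=f(x)$.*

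The local hypothesis does not serve to exclude the groups of 0.4. For example, take $a=2$, $b=33$ and $q\equiv2\pmod{33}$, so that the dimension is 16. A generator of tame inertia has the eigenvalues $-\zeta_{33}^{\pm1\pm2\pm4\pm8\pm16}$. These are the eigenvalues of an element of $\mathrm{Spin}(11)$, and Frobenius permutes them through the Weyl group. What we prove is that if $G_l$ is small, then $\mathrm{MT}$ is equally small. The same argument gives:

**0.8. Theorem.** *Suppose that $J$ has supersingular reduction $J_v$ over $\overline{\mathbb F}_p$ at a place of $\bar k$ of residue characteristic $p\neq l$. Let*
$$\xi\in H^{2j}(J_v^n,\mathbb Q_l(j))=H^{2j}(J^n\otimes\bar k,\mathbb Q_l(j))$$
*be the class of an algebraic cycle on $J_v^n$ with rational coefficients. If an open subgroup of $\mathrm{Gal}(\bar k/k)$ fixes $\xi$, then $\xi$ is a $\mathbb Q_l$-linear combination of Hodge classes.*

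We do not obtain Conjecture 0.2 in general. Even at a supersingular place, we do not know that the Tate classes are spanned by classes $\xi$ of this kind.

**0.9.** The proof runs as follows. At a supercuspidal place the derived group of $G_l$ is defined over a totally real field *inside the endomorphism algebra of the reduction*. Its Hecke orbit is Galois stable, and in a suitable tower of covers of the moduli space it meets a bounded number of residue discs. If $\mathrm{MT}$ were larger than $G_l$, the degree of the Zariski closure of the orbit would grow in this tower. An auxiliary polynomial shows that this is impossible.

Several ideas are borrowed. The description of the residue discs is the one underlying $p$-adic uniformization [15]. The passage to covers of large degree follows the idea of Nori's weak Lefschetz theorem [12]. The extrapolation is Schneider's method from transcendence theory. Ratner's theorem was applied to Hecke orbits by Richard and Yafaev [16].

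## §1. Some remarks on the reduction of $J$

**1.1.** Fix a place of $\bar k$ above a place $v$ of potentially good reduction, of residue characteristic $p\neq l$. Let $J_v$ be the reduction over $\overline{\mathbb F}_p$ and put $D=\mathrm{End}^0(J_v)$. Then $E\subset D$, and $D$ acts on $V_l$. By Tate's theorem, $D\otimes\mathbb Q_l$ is the commutant of a sufficiently divisible power of Frobenius. The Weil group at $v$ acts on $V_l$ through elements of $D^\times$, and inertia acts through a finite group [17].

Let $Z$ be the centre of $E$. Let $I$ be the algebraic group over $\mathbb Q$ of elements $a$ of $D$ which commute with $E$ and satisfy $a^\dagger a=1$, and put $\mathfrak i=\mathrm{Lie}\,I$. The group $I(\mathbb R)$ is compact, because the Rosati involution is positive.

The following proposition is proved in §§2–4.

**1.2. Proposition.** *Let $F$ be a totally real number field and $\lambda\mid l$ a place of $F$. Let $H\subset I\otimes F$ be a connected semisimple subgroup, and put $\mathfrak h_\lambda=\mathrm{Lie}\,H\otimes_FF_\lambda$. If*
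$$\mathrm{Lie}\,G_l\subset Z\otimes F_\lambda+\mathfrak h_\lambda,$$
*then $[\mathrm{Lie\,MT},\mathrm{Lie\,MT}]\subset\mathfrak h_\lambda$ in $\mathrm{End}(V_l)\otimes F_\lambda$.*

**1.3. Lemma.** *If $v$ is supercuspidal, then the derived algebra $\mathfrak g$ of $\mathrm{Lie}\,G_l$ lies in $\mathfrak i\otimes\mathbb Q_l$, and as a subspace it is defined over a totally real number field $F\subset\mathbb Q_l$.*

*Proof.* Let $\varphi$ be a sufficiently divisible power of a Frobenius element at $v$. It commutes with $E$ and with the decomposition group, and it generates a Zariski dense subgroup of a torus. Each element of the Lie algebra of this torus is a scalar plus an element $a$ as in 0.5. Hence $\varphi\in E\otimes\mathbb Q_l$. Everything that commutes with $E$ therefore lies in $D\otimes\mathbb Q_l$. In particular $\mathfrak g\subset\mathfrak i'\otimes\mathbb Q_l$, where $\mathfrak i'=[\mathfrak i,\mathfrak i]$.

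The Weil group acts on $\mathfrak i'$ by conjugation through a finite group $\Phi$, which preserves $\mathfrak g$. By 0.5 the $\Phi$-invariants of $\mathfrak i$ lie in $E$, so they are central in $\mathfrak i$. Thus $(\mathfrak i')^\Phi=0$.

Choose any embedding $\mathbb Q_l\to\mathbb C$. It gives a $\Phi$-stable semisimple subalgebra $\mathfrak g_{\mathbb C}\subset\mathfrak i'_{\mathbb C}$. Consider the symmetric space of conjugations $\theta$ of $\mathfrak i'_{\mathbb C}$ with respect to compact real forms. It contains the conjugation $\theta_0$ defined by $\mathfrak i'_{\mathbb R}$. For two points $\theta,\theta'$ we have $\theta'\theta=\exp(\mathrm{ad}\,X)$ for a unique semisimple $X$ with real eigenvalues, and the geodesic joining them consists of the conjugations $\exp(t\,\mathrm{ad}\,X)\theta$.

If $\Phi$ fixes both points, it fixes $X$, so $X=0$. Hence $\theta_0$ is the only fixed point of $\Phi$. If both points preserve $\mathfrak g_{\mathbb C}$, so does the whole geodesic. Hence the conjugations preserving $\mathfrak g_{\mathbb C}$ form a closed convex $\Phi$-stable set. This set is nonempty by Mostow's theorem [10], and it contains a fixed point of $\Phi$ by Cartan's fixed point theorem. Therefore $\theta_0$ preserves $\mathfrak g_{\mathbb C}$.

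So the ratios of the Plücker coordinates of $\mathfrak g$, in a rational basis of $\mathfrak i'$, are real under every embedding $\mathbb Q_l\to\mathbb C$. They must be totally real algebraic numbers. Lemma 1.3 is proved.

**1.4. Proof of Theorem 0.6.** By 0.3(2) the centre of $\mathrm{Lie}\,G_l$ lies in $Z\otimes\mathbb Q_l$. By Lemma 1.3, Proposition 1.2 applies with $\mathfrak h_\lambda=\mathfrak g$. So $G_l$ contains the derived group of $\mathrm{MT}\otimes\mathbb Q_l$. It remains to use 0.3(1), (3) and (4).

**1.5. Proof of Corollary 0.7.** Let $\varpi$ be a uniformizer at $v$. The substitution $x=\varpi^{1/b}X$, $y=\varpi^{1/a}Y$ gives a model with reduction $Y^a=X^b+c$, where $c\neq0$. This curve has the same genus, so the reduction is potentially good.

A generator of tame inertia acts by $(X,Y)\mapsto(\zeta_bX,\zeta_aY)$. Its eigenvalues on $V_l$ are the distinct numbers $\zeta_a^i\zeta_b^j$ with $0<i<a$ and $0<j<b$. An endomorphism commuting with the decomposition group acts on the eigenline for $\zeta$ by a scalar $s(\zeta)$, and $s(\zeta^q)=s(\zeta)$. By the hypothesis on $q$ we get $s(\zeta^{-1})=s(\zeta)$. If the endomorphism is skew, then also $s(\zeta^{-1})=-s(\zeta)$, so it is zero. Thus $v$ is supercuspidal.

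**1.6. Proof of Theorem 0.8.** Here $D\otimes\mathbb Q_l=\mathrm{End}(V_l)$. Let $H'$ be the smallest $\mathbb Q$-subgroup of $\mathbb G_m\cdot I$ such that $G_l\subset H'\otimes\mathbb Q_l$. It is connected, and it is reductive because $I(\mathbb R)$ is compact. Its centre commutes with $G_l$ and with $E$, so it lies in the torus $Z^\times$. Apply Proposition 1.2 to the derived group of $H'$, with $F=\mathbb Q$. Together with 0.3(3), it gives $\mathrm{MT}\otimes\mathbb Q_l\subset H'\otimes\mathbb Q_l$.

Divisor classes generate the even cohomology of $J_v^n$ over $\mathbb Q_l$, and intersection numbers are rational. Hence the rational polynomials in divisor classes form a $\mathbb Q$-structure on $H^{2j}(J_v^n,\mathbb Q_l(j))$ which contains $\xi$. Divisor classes correspond to symmetric elements of $M_n(D)$, on which $\mathbb G_m\cdot I$ acts by conjugation. So the stabilizer of $\xi$ is a $\mathbb Q$-subgroup. It contains $G_l$, hence $H'$, hence $\mathrm{MT}\otimes\mathbb Q_l$.

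## §2. On a Galois-stable Hecke orbit

**2.1.** We begin the proof of Proposition 1.2. After replacing $F$ by a totally real extension, we may assume that $H$ splits over $F_\lambda$. We replace $H$ by its simply connected cover, keeping the same letter, and put $\mathcal H=H(F_\lambda)$. This group is generated by unipotent one-parameter subgroups.

Polarize $J\otimes\mathcal O_F$ by means of the trace form. Zarhin's trick gives a principally polarized abelian variety $B$ with an action of $\mathcal O_F$ which is isogenous to $(J\otimes\mathcal O_F)^8$, compatibly with the polarizations and with $\mathcal O_F$. Put $r=\dim B$ and $T=T_l(B)$. The group $H(F)$ acts on the reduction $B_v$ by quasi-isogenies which preserve the polarization. The group $\mathcal H$ acts on the $\lambda$-component $(V_l\otimes F_\lambda)^8$ of $T\otimes\mathbb Q_l$. We let it act trivially on the other components.

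Fix an integer $N\geq3$ prime to $lp$, and a level $N$ structure on $B$. Let $\mathcal A$ be the fine moduli scheme over $\mathbb Z[1/lN]$ of principally polarized abelian varieties of dimension $r$ with level $N$ structure. Fix a locally closed embedding of $\mathcal A$ in a projective space.

The statement of 1.2 allows us to enlarge $k$. We assume that $B$, its endomorphisms and its level structure are defined over $k$, that $B$ has good reduction at $v$, and that the Galois group acts on $V_l$ through $G_l$.

**2.2.** For $g\in\mathcal H$ let $B_g\in\mathcal A(\bar k)$ be the abelian variety which is $l$-power isogenous to $B$ and has Tate module $gT$. Let $|g|$ be the least $m\ge0$ such that $l^mT\subset gT$. Since $g$ is symplectic, $|g^{-1}|=|g|$. Also $|gg'|\le|g|+|g'|$.

Let $U$ be the group of $\mathcal O_F$-linear automorphisms of $T$ whose $\lambda$-component lies in the algebraic group $Z^\times\cdot H$. It is a compact $l$-adic Lie group. It contains the image of the stabilizer $K$ of $T$ in $\mathcal H$. By the hypothesis of 1.2 it also contains the Galois image.

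Let $\mathcal A_n\to\mathcal A$ be the finite étale cover whose fibre over $X$ is the set of $U$-orbits of isomorphisms $T/l^nT\to X[l^n]$. The isomorphism $g:T\to gT$ defines a point $y_g\in\mathcal A_n(\bar k)$ above $B_g$, which depends only on $gK$. The Galois group acts on $\mathcal H$ by conjugation, and $\sigma g=(\sigma g\sigma^{-1})\sigma$ with $\sigma\in U$. Hence
$$\sigma(y_g)=y_{\sigma g\sigma^{-1}},\qquad |\sigma g\sigma^{-1}|=|g|.\tag{2.2.1}$$

*From now on, implied constants do not depend on $n$ or $g$.*

**2.3.** Fix a basis of $T$ and a locally closed projective embedding of the $2r$-th fibre power of the universal abelian scheme. A point of $\mathcal A_n$ determines a set of at most $l^{4r^2n}$ points of this fibre power. The product of the corresponding linear forms (the Chow form of the set) defines a morphism
$$c_n:\mathcal A_n\to\mathbb P^{s_n}$$
over $\mathbb Z[1/lN]$. It is injective on geometric points.

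Let $h$ denote the absolute logarithmic Weil height. An isogeny changes the Faltings height by at most half the logarithm of its degree, and $h$ on $\mathcal A$ is bounded linearly in terms of the Faltings height [3]. The torsion points of the fibre above a point $X$ have height $\ll1+h(X)$, by the comparison of naive and canonical heights in families [8]. Consequently
$$h(B_g)\ll1+|g|,\qquad h(c_n(y_g))\ll l^{4r^2n}(1+|g|).\tag{2.3.1}$$

**2.4.** Let $\mathcal O$ be the ring of integers in the completed maximal unramified extension of $k_v$. By the chosen place of $\bar k$, every $y_g$ becomes a point of $\mathcal A_n(\mathcal O)$.

A fixed power of $p$ times any endomorphism of $B_v[p^\infty]$ lifts to the Artinian ring $\mathcal O/p^2$. So we can choose a $\mathbb Z_p$-lattice $\mathfrak k\subset\mathrm{Lie}\,H\otimes_{\mathbb Q}\mathbb Q_p$ with
$$[\mathfrak k,\mathfrak k]\subset p^2\mathfrak k,\qquad \mathfrak k\subset p^2\,\mathrm{End}(B[p^\infty]\otimes\mathcal O/p^2).$$
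Let $\xi_1,\dots,\xi_e$ be a basis of $\mathfrak k$. The sets $C_j=\exp(p^j\mathfrak k)$, $j\geq1$, are open subgroups of $H(F\otimes\mathbb Q_p)$. The cosets of $C_j$ in $C_1$ correspond under $\exp$ to the classes of $p\mathfrak k$ modulo $p^j\mathfrak k$.

Let $\Gamma$ consist of the elements of $H(F)\cap C_1$ which preserve the Tate module of $B$ at every finite place $\mathfrak q\ne\lambda$ of $F$ not above $p$, and which act trivially on $B[N]$. By strong approximation, $\Gamma$ is dense in $C_1$. By the finiteness of class numbers [1],
$$\mathcal H=\bigcup_i\Gamma g_iK$$
for finitely many $g_i$. We enlarge $k$ so that the Galois group fixes the cosets $g_iK$. This can be done by an extension unramified at $v$, so $\mathcal O$ is unchanged. By (2.2.1), the points $y_{g_i}$ are then $k$-rational for all $n$.

**2.5. Lemma.** *For each $i$ and $n$ there is a morphism*
$$\Psi_i:\mathrm{Spf}\,\mathcal O\langle t_1,\dots,t_e\rangle\to\mathcal A_n,$$
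*constant modulo $p$, with the following property. If $\gamma\in\Gamma$ and $\gamma^{-1}=\exp(p\sum t_a\xi_a)$ with $t\in\mathbb Z_p^e$, then $y_{\gamma g_i}=\Psi_i(pt)$. In particular, $y_{\gamma g_i}$ and $y_{g_i}$ have the same reduction.*

*Proof.* All the $B_g$ have the same $p$-divisible group as $B$. Let $\mathbb D$ be the value on $\mathcal O$ of its covariant Dieudonné crystal, and let $\mathrm{Fil}\subset\mathbb D$ be the Hodge filtration. The automorphism $u(t)=\exp(\sum t_a\xi_a)$ of $\mathbb D\otimes\mathcal O\langle t\rangle$ preserves the polarization form and is congruent to 1 modulo $p^2$.

The ideal $(p^2)$ has topologically nilpotent divided powers. By the theorems of Grothendieck–Messing and Serre–Tate [9], the filtration $u(t)\mathrm{Fil}$ defines a principally polarized deformation of $B_{g_i}\otimes\mathcal O/p^2$ over $\mathcal O\langle t\rangle$. The level structures lift uniquely. This defines $\Psi_i$.

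The quasi-isogeny $\gamma$ is an isomorphism from $B_{g_i}\otimes\mathcal O/p^2$ to $B_{\gamma g_i}\otimes\mathcal O/p^2$, since it induces isomorphisms of all Tate modules prime to $p$ and of the $p$-divisible groups. It respects the polarizations and the level $N$ structures. It also respects the $U$-orbits, because its components at the places $\mathfrak q\mid l$ other than $\lambda$ define an element of $U$. The inverse image under $\gamma$ of the Hodge filtration of $B_{\gamma g_i}$ is $\gamma^{-1}\mathrm{Fil}=u(pt)\mathrm{Fil}$. Lemma 2.5 is proved.

**2.6. Lemma.** *There is a constant $\rho$ such that every coset of $C_j$ in $C_1$ contains an element $\gamma\in\Gamma$ with $|\gamma|\ll j^\rho$.*

*Proof.* This is the Solovay–Kitaev argument, as in [5]. Let $\delta(j)$ be the least number such that every coset of $C_j$ contains some $\gamma\in\Gamma$ with $|\gamma|\le\delta(j)$. It is finite, since $\Gamma$ is dense.

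As $H$ is semisimple, there are $c$ and $s$ such that every element of $p^c\mathfrak k$ is a sum of $s$ brackets of elements of $\mathfrak k$. For $X,Y\in\mathfrak k$, the commutator of $\exp(p^jX)$ and $\exp(p^jY)$ is $\exp(p^{2j}[X,Y])$ modulo $C_{3j}$. Its class depends only on the classes of the two entries modulo $C_{2j}$.

Given a coset of $C_{3j}$, first approximate it modulo $C_{2j+c}$ by an element of $\Gamma$. Then correct the error by $s$ commutators of elements of $\Gamma$. This gives $\delta(3j)\le(4s+1)\delta(2j+c)$, and the lemma follows by iteration.

## §3. The Zariski closure of the orbit

**3.1.** Put $\Lambda=H_1(B(\mathbb C),\mathbb Z)$ and $\mathrm{Sp}=\mathrm{Sp}(\Lambda\otimes\mathbb Q)$. Let $x$ be the point of the Siegel space defined by $B$. Its Mumford–Tate group is $\mathrm{MT}$. Let $\Delta$ be the group of symplectic automorphisms of $\Lambda\otimes\mathbb Z[1/l]$ congruent to 1 modulo $N$. There is a continuous map
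$$\Delta\backslash\big(\mathrm{Sp}(\mathbb R)\times\mathrm{Sp}(\mathbb Q_l)\big)\longrightarrow\mathcal A_n(\mathbb C).$$
It sends $(a,g)$ to the variety with complex structure $ax$, Tate module $gT$ and level structure $g$. In particular it sends $(1,g)$ to $y_g$ for $g\in\mathcal H$.

We apply the $S$-arithmetic form of Ratner's orbit closure theorem [19] to $\mathcal H$, which is generated by unipotent one-parameter subgroups. It gives a connected $\mathbb Q$-subgroup $L\subset\mathrm{Sp}$ such that the image of $\mathcal H$ lies in $L(\mathbb Q_l)$, and the closure of $\Delta\mathcal H$ is $\Delta L'$ for a subgroup $L'$ of finite index in $L(\mathbb R)\times L(\mathbb Q_l)$. In particular, this closure contains $L(\mathbb R)^+$.

Let $X$ be the smallest weakly special subvariety of the Siegel space containing $L(\mathbb R)^+x$. Then $X=M(\mathbb R)^+x$, where $M$ is the connected algebraic monodromy group of $X$. It is a semisimple $\mathbb Q$-group, and $\mathrm{MT}$ normalizes it (see [13, §2]). Put $\mathfrak m=\mathrm{Lie}\,M$ and $d=\dim X$.

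Let $X_n$ be the image of $X\times\{1\}$ in $\mathcal A_n(\mathbb C)$. It is a closed irreducible subvariety of dimension $d$. Let $Y\subset\mathcal A\otimes k$ be the Zariski closure of the Galois-stable set $\{B_g: g\in\mathcal H\}$.

**3.2. Lemma.**

1) *$\dim Y\le d$.*

2) *The Zariski closure of $\{y_g: g\in\mathcal H\}$ contains $X_n$.*

3) *$[\mathrm{Lie\,MT},\mathrm{Lie}\,L]\subset\mathfrak m$.*

*Proof.* 1) By [1], the group $\Delta\cap L(\mathbb R)^+$ has finitely many orbits on the set of lattices $gT$ with $g\in L(\mathbb Q_l)$. So all the $B_g$ lie in the images of finitely many sets $X\times\{a\}$, which are subvarieties of dimension $d$.

2) By 3.1 the closure contains the image of the connected irreducible semialgebraic set $L(\mathbb R)^+x$. The Ax–Lindemann theorem [13, Theorem 6.1] says that a subvariety of the coarse moduli space containing the image of such a set contains a weakly special subvariety which also contains it. By the minimality of $X$, the Zariski closure of the image of $L(\mathbb R)^+x$ in $X_n$ has dimension $d$. Hence it equals $X_n$.

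3) By minimality, the group $L(\mathbb Q)\cap L(\mathbb R)^+$ preserves $X$, so it normalizes $M$. This group is Zariski dense in $L$. Hence $\mathrm{Lie}\,L\subset\mathfrak m\oplus\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak m$ in $\mathrm{Lie\,Sp}$. Both summands are rational Hodge substructures at $x$.

Since $L(\mathbb R)^+x\subset M(\mathbb R)^+x$, the $\mathfrak c$-component of an element of $\mathrm{Lie}\,L$ gives the zero tangent vector at $x$. So this component is rational and of type $(0,0)$, and it commutes with $\mathrm{MT}$. As $\mathrm{MT}$ normalizes $\mathfrak m$, the assertion follows. Lemma 3.2 is proved.

**3.3. Lemma.** *If $\mathfrak m\otimes\mathbb Q_l\not\subset\mathrm{Lie}\,U$, then every fibre of $X_n\to X_0$ has $\gg l^n$ points.*

*Proof.* Put $\Delta_M=\Delta\cap\mathrm{Aut}(\Lambda)\cap M(\mathbb R)^+$. For $x'\in X$ and $\delta\in\Delta_M$, the pairs $(\delta^{-1}x',1)$ and $(x',\delta)$ have the same image. So a fibre has at least as many points as there are cosets $\delta U$ modulo $l^n$.

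The group $\Delta_M$ is Zariski dense in the semisimple group $M$, so its $l$-adic closure is open in $M(\mathbb Q_l)$. Choose a small $\eta\in\mathfrak m\otimes\mathbb Q_l$ outside $\mathrm{Lie}\,U$ such that the closure contains $\exp(t\eta)$ for all $t\in\mathbb Z_l$. If $\eta$ is small enough, the distance from $\exp(t\eta)$ to the analytic submanifold $U$ is $\gg|t|_l$. So these elements represent $\gg l^n$ cosets. Lemma 3.3 is proved.

## §4. The auxiliary polynomial

**4.1. Proposition.** $\mathfrak m\otimes\mathbb Q_l\subset\mathrm{Lie}\,U$.

Assume the contrary and take $n$ large. We shall construct a polynomial which vanishes at every $y_g$ but not identically on $X_n$. This contradicts Lemma 3.2(2).

**4.2.** By Lemma 3.3 there is an integer $\nu$, with $l^n\ll\nu\le l^n$, such that every fibre of $X_n\to X_0$ has at least $\nu$ points. The map $c_n$ is injective, and $\nu$ distinct points of a projective space impose independent conditions on forms of degree $\nu$. So for each fibre there are $\nu$ monomials of degree $\nu$ in the coordinates of $c_n$ which are linearly independent on it. There are finitely many choices of monomials. Hence one choice $\mu_1,\dots,\mu_\nu$ works over a Zariski dense subset of $X_0$.

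Among the homogeneous coordinates on $\mathcal A$, choose $x_0,\dots,x_d$ which are algebraically independent on the cone over $X_0$. Put $\kappa=l^{(4r^2+1)n}$. Consider the bihomogeneous polynomials
$$f=\sum_{a=1}^\nu P_a(x_0,\dots,x_d)\,\mu_a,$$
where the $P_a$ are forms of degree $\kappa$ with integer coefficients. There are at least $\nu\kappa^d/d!$ coefficients. By the choice of the $\mu_a$, a nonzero $f$ does not vanish identically on $X_n$.

For $y\in\mathcal A_n(\mathcal O)$ we compute $|f(y)|_v$ with both systems of homogeneous coordinates normalized to have maximum absolute value 1.

**4.3. Lemma.** *There is a nonzero $f$, with coefficients of absolute value at most $2^\kappa$, such that*
$$-\log|f(y_g)|_v\gg\kappa\,l^{n/(d+1)}\qquad\text{for all }g\in\mathcal H.$$

*Proof.* Let $\mathcal Y$ be the closure of $Y$ in $\mathcal A$ over the ring of integers of $k_v$. Let $R_i$ be its completed local ring at the reduction of $B_{g_i}$, with maximal ideal $\mathfrak n_i$. This ring does not depend on $n$. It has finite residue field, and its dimension is at most $d+1$ by Lemma 3.2(1). Hence
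$$\sum_i\log\mathrm{Card}(R_i/\mathfrak n_i^b)\ll b^{d+1}.$$

The cover $\mathcal A_n\to\mathcal A$ is étale and $y_{g_i}$ is $k$-rational. So $\mathrm{Spec}\,R_i\to\mathcal A$ has a unique lifting to $\mathcal A_n$ through the reduction of $y_{g_i}$. Choose one coordinate from each system which is a unit at that point. Dividing $f$ by suitable powers of them, we obtain an element $f_i\in R_i$ which depends additively on $f$.

There are at least $2^{\nu\kappa^{d+1}/d!}$ polynomials with coefficients between $0$ and $2^\kappa$. By the pigeonhole principle, two of them have the same image in $\prod_iR_i/\mathfrak n_i^b$ for some $b\gg\kappa\nu^{1/(d+1)}$. Let $f$ be their difference.

By Lemma 2.5 every $y_g$ has the same reduction as some $y_{g_i}$. So it comes from a local homomorphism $R_i\to\mathcal O$, and the valuation of $f(y_g)$ is at least $b$. Lemma 4.3 is proved.

**4.4.** Fix this $f$. Suppose that $-\log|f(y_{g'})|_v\geq\beta$ for all $g'\in\mathcal H$, and let $g$ be an element with $f(y_g)\neq0$. By (2.2.1), the estimate holds at *every* place above $v$ of the field of definition of $y_g$. Let $\|f\|$ be the sum of the absolute values of the coefficients of $f$. The product formula and (2.3.1) give
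$$\beta\ll\kappa\,h(B_g)+\nu\,h(c_n(y_g))+\log\|f\|\ll\kappa(1+|g|).\tag{4.4.1}$$

Together with Lemma 4.3, this shows that there is an integer $m_0\gg l^{n/(d+1)}$ such that
$$f(y_g)=0\qquad\text{whenever }|g|\le m_0.$$
Note that $\kappa\ll m_0^{\omega}$, where $\omega=(4r^2+1)(d+1)$.

**4.5. Lemma.** *Let $\psi\in\mathcal O\langle t_1,\dots,t_e\rangle$. Suppose that every residue class of $\mathbb Z_p^e$ modulo $p^j$ contains a point $t$ with $\psi(pt)=0$. Then $\psi(pt)\in p^{p^j}\mathcal O$ for all $t\in\mathbb Z_p^e$.*

*Proof.* Write
$$\psi(pt)=\sum_\alpha b_\alpha\binom{t_1}{\alpha_1}\cdots\binom{t_e}{\alpha_e},\qquad b_\alpha\in p^{\alpha_1+\dots+\alpha_e}\mathcal O.$$
The terms in which some $\alpha_a\geq p^j$ are divisible by $p^{p^j}$. Modulo $p$, the remaining $p^{je}$ products of binomial coefficients depend only on $t$ modulo $p^j$. Their matrix of values on $\{0,\dots,p^j-1\}^e$ is unitriangular. Hence their matrix of values on any system of representatives modulo $p^j$ is invertible over $\mathbb Z_p$. Taking the given zeros as representatives, we see that the remaining $b_\alpha$ are also divisible by $p^{p^j}$. Lemma 4.5 is proved.

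**4.6.** Let $m\geq m_0$, and suppose that $f(y_g)=0$ whenever $|g|\le m$. Choose $j$ with $m^{\omega+2}\le p^j<p\,m^{\omega+2}$. By Lemma 2.6, every coset of $C_{j+1}$ in $C_1$ contains an element $\gamma^{-1}\in\Gamma$ with $|\gamma|\ll(\log m)^\rho$. Since $m_0$ is large, $|\gamma g_i|\le m$ for all $i$, and therefore $f(y_{\gamma g_i})=0$.

Let $\psi_i\in\mathcal O\langle t\rangle$ be the pullback of $f$ by $\Psi_i$, normalized as in 4.3. By Lemma 2.5 it satisfies the hypothesis of Lemma 4.5. Every $y_g$ has the form $\Psi_i(pt)$, so
$$-\log|f(y_g)|_v\gg m^{\omega+2}\qquad\text{for all }g\in\mathcal H.$$
If $|g|=m+1$ and $f(y_g)\neq0$, then (4.4.1) gives $m^{\omega+2}\ll\kappa m\ll m^{\omega+1}$. The constants do not depend on $m$ or $n$, so this is impossible when $n$ is large.

By induction on $m$, the polynomial $f$ vanishes at every $y_g$. This is the contradiction announced in 4.1. Proposition 4.1 is proved.

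**4.7.** We have $\mathfrak h_\lambda\subset\mathrm{Lie}\,L\otimes\mathbb Q_l$. Lemma 3.2(3) and Proposition 4.1, restricted to the $\lambda$-component, give
$$[\mathrm{Lie\,MT},\mathfrak h_\lambda]\subset Z\otimes F_\lambda+\mathfrak h_\lambda.$$
Since $\mathfrak h_\lambda=[\mathfrak h_\lambda,\mathfrak h_\lambda]$ and $Z$ commutes with $\mathfrak h_\lambda$, the Jacobi identity shows that $\mathrm{Lie\,MT}$ normalizes $\mathfrak h_\lambda$.

Every derivation of $\mathfrak h_\lambda$ is inner. So an element of $\mathrm{Lie\,MT}$ can be written as $a+c$, where $a\in\mathfrak h_\lambda$ and $c$ commutes with $\mathfrak h_\lambda$. The element $c$ commutes with $E$, because $\mathrm{MT}$ and $H$ do. By the hypothesis of 1.2 it then commutes with $G_l$, so it lies in $E\otimes F_\lambda$ by Faltings' theorem. Hence $c\in Z\otimes F_\lambda$.

Thus $\mathrm{Lie\,MT}\subset Z\otimes F_\lambda+\mathfrak h_\lambda$, and its derived algebra lies in $\mathfrak h_\lambda$. This proves Proposition 1.2, and with it Theorem 0.6, Corollary 0.7 and Theorem 0.8.

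## References

1. A. Borel, *Some finiteness properties of adele groups over number fields*, Publ. Math. IHÉS 16 (1963).
2. P. Deligne, *Hodge cycles on abelian varieties*, in Lecture Notes in Math. 900, Springer, 1982.
3. G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).
4. W. Gajda, M. Hindry, *Remarks on a theorem of Pink in presence of bad reduction*, arXiv:2307.10140.
5. A. Gamburd, M. Shahshahani, *Uniform diameter bounds for some families of Cayley graphs*, Int. Math. Res. Not. (2004).
6. C. Hall, *An open-image theorem for a general class of abelian varieties*, Bull. London Math. Soc. 43 (2011).
7. M. Larsen, R. Pink, *Abelian varieties, $l$-adic representations, and $l$-independence*, Math. Ann. 302 (1995).
8. Yu. I. Manin, Yu. G. Zarhin, *Height on families of abelian varieties*, Mat. Sb. 89 (1972).
9. W. Messing, *The crystals associated to Barsotti–Tate groups*, Lecture Notes in Math. 264, Springer, 1972.
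10. G. D. Mostow, *Self-adjoint groups*, Ann. of Math. 62 (1955).
11. R. Noot, *Abelian varieties with $l$-adic Galois representation of Mumford's type*, J. reine angew. Math. 519 (2000).
12. M. V. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).
13. J. Pila, J. Tsimerman, *Ax–Lindemann for $\mathcal A_g$*, Ann. of Math. 179 (2014); arXiv:1206.2663.
14. R. Pink, *$l$-adic algebraic monodromy groups, cocharacters, and the Mumford–Tate conjecture*, J. reine angew. Math. 495 (1998).
15. M. Rapoport, Th. Zink, *Period spaces for $p$-divisible groups*, Ann. of Math. Studies 141, Princeton, 1996.
16. R. Richard, A. Yafaev, *Inner Galois equidistribution in $S$-Hecke orbits*, preprint, 2017.
17. J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
18. S. G. Tankeev, *On weights of $l$-adic representation*, preprint, 1997.
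19. G. Tomanov, *Orbits on homogeneous spaces of arithmetic origin and approximations*, Adv. Stud. Pure Math. 26 (2000), 265–297.
20. A. Vasiu, *Some cases of the Mumford–Tate conjecture and Shimura varieties*, Indiana Univ. Math. J. 57 (2008); arXiv:math/0212066.
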